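\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\title{\textbf{\Large Depinning and KPZ Scaling Limits for Stefan Problems\\ Driven by Space-Time White Noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine the large-time behaviour of the interface in the two-phase Stefan problem on the line with growth rate $a$ and linear multiplicative space-time white noise. There is a depinning transition at $a=1/24$. Below this value the interface converges to a finite limit. Above it, the interface moves on the scale $t^{2/3}$ and converges after rescaling to the competition interface of the directed landscape. At the critical value, and in a window around it, the Stefan condition survives the rescaling. The limit then solves a new free boundary problem posed in the directed landscape, and we prove that this problem has a unique solution. Neither scaling limit depends on the latent heat.
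\end{abstract}

\section{Introduction}

In a Stefan problem two phases meet at an interface, which moves at a speed set by the fluxes that reach it. We study the following stochastic version on the real line:
\begin{equation}\label{stefan}
\begin{split}
&\frac{\partial u^i}{\partial t}=\frac12\Delta u^i+au^i+u^i\dot W,\qquad i=1,2,\\
&\ell\,p'(t)=-\frac12\Big(\frac{\partial u^1}{\partial x}(t,p(t)^-)+\frac{\partial u^2}{\partial x}(t,p(t)^+)\Big).
\end{split}
\end{equation}
The profile $u^1\ge0$ lives to the left of $p(t)$, the profile $u^2\ge0$ lives to the right, and both vanish at $p(t)$. Here $\dot W$ is space-time white noise, $a\in\R$ is a growth rate and $\ell>0$ is the latent heat. In models of a limit order book, $u^1$ and $u^2$ are the volumes of buy and sell orders and $p$ is the price. We ask how $p$ moves over long times.

Kim, Zheng and Sowers \cite{KZS} solved a one-phase problem of this kind with spatially coloured noise, and Zheng and Sowers \cite{ZS} treated white noise. Two-phase models for order books were developed by Keller-Ressel and M\"uller \cite{KM} and M\"uller \cite{Mu}. Hambly and Kalsi \cite{HK} proved existence and uniqueness up to a blow-up time for a general class of reflected two-phase problems with white noise. Linear volatility with the classical interface law is one of their main examples. It preserves positivity, so no reflection is needed. Their profiles live in a window of fixed length around $p(t)$, whereas we work on the whole line, and this is essential for our results. Later work treats Malliavin differentiability \cite{ADKT} and blow-up under transport noise \cite{LS}. We know of no earlier large-time limit theorem for the interface in these models.

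We show that, for initial profiles of order one, there are three regimes.
\begin{enumerate}[(i)]
\item If $a<1/24$, the interface is pinned: $p(t)$ converges exponentially fast.
\item If $a=1/24$, the interface moves on the scale $t^{2/3}$. Its scaling limit solves a Stefan problem in the directed landscape, and stands still on some time intervals.
\item If $a>1/24$, the interface again moves on the scale $t^{2/3}$. The variable $p(t)/(2^{1/3}t^{2/3})$ converges in law to the location of the maximum of the Airy$_2$ process minus a parabola.
\end{enumerate}
Thus the stochastic Stefan problem belongs to the Kardar--Parisi--Zhang (KPZ) universality class, and the price in this model is diffusive for no value of $a$.

The number $-1/24$ is the almost sure growth rate of the linear stochastic heat equation \cite{ACQ}. The directed landscape was constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}, and Wu \cite{Wu} proved that the logarithm of the Green's function of the linear equation converges to it. This is our main external input. Competition interfaces were introduced by Ferrari and Pimentel \cite{FP} and studied in the landscape by Rahman and Vir\'ag \cite{RV}. Dauvergne and Zhang \cite{DZ} constructed landscapes with a fixed wall. In regime (ii) the wall is itself the unknown. A link between noisy reaction-diffusion fronts and the KPZ equation was proposed on physical grounds in \cite{TRCS}.

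There are two main difficulties. First, we can bound the total variation of $p$ only by the size of the solution, so the heat exchanged at the interface is not obviously small. We show that it cancels, up to a polynomial error and a fixed fraction of the solution. Second, the critical limit problem has a feedback at every scale, since the wall determines which paths survive and the surviving paths move the wall. We prove a comparison principle for strictly ordered data. We then create a strict ordering at almost no cost in total variation, using a representation due to Sarkar and Vir\'ag \cite{SV}. The scheme of combining strict comparison with a symmetry comes from the theory of front propagation \cite{BSS}.

Section 2 defines solutions and states the results. Section 3 proves comparison and uniqueness for the limit problem. Section 4 contains the key estimates, and Section 5 proves the main theorems. Section 6 shows that the critical interface both moves and sticks. The construction of solutions to (\ref{stefan}) and the bounds on the Green's function are in the appendices.

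\section{Notion of Solution and Statement of Main Theorems}

Let $\mathcal F_t$ be the augmented filtration of $W$, and put $\lambda:=a-1/24$. Extend the profiles by zero and set $u=u^1-u^2$, so that $u^1=u^+$ and $u^2=u^-$. We assume throughout that $p(0)=0$ and that $u_0$ is deterministic, bounded and measurable, with
\begin{equation}\label{data}
x\,u_0(x)\le0,\qquad \liminf_{|x|\to\infty}|u_0(x)|>0 .
\end{equation}
Formally, the distribution $\frac12\Delta u$ has an atom at $p(t)$, and the Stefan condition says that its mass is $\ell p'(t)$. The enthalpy $X=u+\ell\one_{\{x<p(t)\}}$ therefore satisfies
\begin{equation}\label{enthalpy}
\frac{\partial X}{\partial t}=\frac12\Delta u+au+u\dot W
\end{equation}
on the whole line. Let $\rho(x)=1/\cosh x$ and $V=L^2(\R,\rho^2\dd x)$.

\begin{defn}
A solution of (\ref{stefan}) is an adapted pair $(u,p)$ such that
\begin{enumerate}[(i)]
\item $p$ is continuous, $u$ is weakly continuous in $V$, and $\E\int_0^T\|u(t)\|_V^2\dd t<\infty$ for all $T$;
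\item for every $t$, $(p(t)-x)u(t,x)\ge0$ for almost every $x$;
\item for every $\varphi\in C_c^\infty(\R)$, almost surely for all $t$,
\[
\langle u(t)-u_0,\varphi\rangle+\ell\int_0^{p(t)}\varphi\dd x=\int_0^t\langle u,\tfrac12\varphi''+a\varphi\rangle\dd s+\int_0^t\!\!\int_\R u\varphi\,W(\mathrm dx,\mathrm ds).
\]
\end{enumerate}
\end{defn}

\begin{prop}\label{wellposed}
There is a unique solution. The path $p$ has locally finite variation, and $\E\exp(\max_{s\le t}|p(s)|)\le Ce^{Ct}$, with $C$ uniform for $a$ in a bounded set.
\end{prop}

We recall from \cite{DOV} the facts we need about the directed landscape $\LL(s,y;t,x)$, $s<t$. It is a random continuous function, independent over disjoint time intervals, with
\[
\LL(s,y;t,x)=\max_z\big[\LL(s,y;r,z)+\LL(r,z;t,x)\big],\qquad s<r<t.
\]
Its law is invariant under translations, under reflection in space, and under scaling time, space and height by $c^3$, $c^2$ and $c$. Almost surely, for each $T$ there is an $M$ such that
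\begin{equation}\label{shape}
\Big|\LL(s,y;t,x)+\frac{(x-y)^2}{t-s}\Big|\le M(t-s)^{1/4}(1+|x|+|y|),\qquad 0\le s<t\le T
\end{equation}
(see \cite[Corollary 10.7]{DOV}). For $\mu\in\R$ put $\LL^\mu(s,y;t,x)=\LL(s,y;t,x)+\mu(t-s)$. A \emph{path} is a continuous function $\pi:[s,t]\to\R$. Its \emph{weight} is
\[
|\pi|_\mu=\inf_{s=t_0<\dots<t_m=t}\ \sum_{j=1}^m\LL^\mu(t_{j-1},\pi(t_{j-1});t_j,\pi(t_j)).
\]
Refining a partition decreases the sum, so weights add under concatenation. Almost surely, any two points at different times are joined by a \emph{geodesic}, that is, a path whose weight is the value of $\LL^\mu$ at its endpoints. Define
\[
g^1(t,x)=\max_{y\le0}\LL(0,y;t,x),\qquad g^2(t,x)=\max_{y\ge0}\LL(0,y;t,x),\qquad g=\max(g^1,g^2).
\]
The \emph{competition interface} $I(t)$ is the unique zero of $g^1(t,\cdot)-g^2(t,\cdot)$, with $I(0)=0$ (see Lemma \ref{interface}). Let $\mathcal T$ be the maximiser of $\LL(0,\cdot\,;1,0)$, which is an Airy$_2$ process minus a parabola. It is almost surely unique \cite{CH} and has an explicit symmetric density \cite{MQR}.

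We now formulate the critical limit problem. Let $P$ be a continuous function and let $t>0$. A path $\pi$ on $[0,t]$ with $\pi(t)=P(t)$ is of \emph{type 1} if $\pi\le P$, and \emph{strictly of type 1} if $\pi<P$ on $[0,t)$. Type 2 is defined by reversing the inequalities. Let $h^i(t)\in[-\infty,\infty)$ be the supremum of the weights of the paths of type $i$ on $[0,t]$.

\begin{defn}\label{limitproblem}
A continuous function $P$ solves the \emph{landscape Stefan problem} with parameter $\mu$ if the following hold for every $t>0$ in its domain.
\begin{enumerate}
\item[(S1)] Every path on $[0,t]$ which is strictly of type 1 has weight at most $\max(h^2(t),0)$. The same holds with the types exchanged.
\item[(S2)] If $h^1(t)<0$, then $P$ is nonincreasing on $[t-\kappa,t]$ for some $\kappa>0$. If $h^2(t)<0$, then $P$ is nondecreasing on such an interval.
\end{enumerate}
\end{defn}

One should think of $h^i(t)$ as the rescaled logarithm of phase $i$ near the interface. On this scale the latent heat sits at level $0$. Condition (S2) says that a phase below this level cannot advance. Condition (S1) says that the interface gives way before one phase can exceed both the latent heat and the other phase.

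A \emph{random solution} is a random continuous function, defined on a standard probability space together with $\LL$, which is almost surely a solution. It need not be adapted.

\begin{thm}\label{limitthm}
For each $\mu\in\R$ the landscape Stefan problem has a random solution $\cP_\mu$ on $[0,\infty)$ with $\cP_\mu(0)=0$. It is a measurable function of $\LL$, and every random solution started at $0$ equals it almost surely.
\end{thm}

\begin{thm}\label{main}
Let $(u,p)$ solve (\ref{stefan}), with any $\ell>0$ and any initial data as in (\ref{data}). Put
\[
P_N(t)=\frac{p(2N^3t)}{2N^2}.
\]
\begin{enumerate}[(i)]
\item If $a<1/24$, then almost surely $p$ has finite variation on $[0,\infty)$, and $|p(t)-p(\infty)|\le e^{\lambda t+O(\sqrt t)}$.
\item If $a=1/24+\mu/(2N^2)$ with $\mu\in\R$ fixed, then $P_N\to\cP_\mu$ in law in $C([0,\infty))$ as $N\to\infty$.
\item If $a>1/24$ is fixed, then $P_N\to I$ in law in $C([0,\infty))$. In particular $p(t)/(2^{1/3}t^{2/3})\to\mathcal T$ in law as $t\to\infty$.
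\end{enumerate}
\end{thm}

\begin{rem}
In the normalisation of \cite{HK} the profiles solve $\partial_tu^i=\Delta u^i+\alpha u^i+\sigma u^i\dot W$. The variables $(\sigma^4t/2,\sigma^2x/2)$ turn this into (\ref{stefan}) with $a=2\alpha/\sigma^4$. The transition is then at $\alpha=\sigma^4/48$, and above it $p(t)/(2\sigma t)^{2/3}\to\mathcal T$.
\end{rem}

\section{The Limit Problem and the Corresponding Comparison Principle}

The first two results are deterministic. They apply to realisations of the landscape which satisfy (\ref{shape}) with given $M$ and $T$. Constants may depend on $M$, $T$ and $\mu$.

\begin{lem}\label{paths}
\begin{enumerate}[(i)]
\item Let $\pi$ be a path on $[0,t]$, $t\le T$, with $|\pi(t)|\le B$ and $|\pi|_\mu\ge-B$. Then $|\pi(s')-\pi(s)|\le C_B|s'-s|^{1/2}$. The same holds if $\pi$ is defined only on a partition of $[0,t]$ and the corresponding sum of $\LL^\mu$ is at least $-B$.
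\item A solution with $|P(0)|\le1$ satisfies $|P(t)-P(0)|\le C\sqrt t$ on $[0,T]$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Use the partition $0\le s<s'\le t$, and let $D$ be the sum of the quotients $(\text{increment of }\pi)^2/(\text{increment of time})$ over its intervals. By Cauchy--Schwarz, the values of $\pi$ on this partition are within $\sqrt{TD}$ of $\pi(t)$. So (\ref{shape}) gives $-B\le-D+C_B(1+\sqrt D)$, and $D$ is bounded.

(ii) Let $t$ be the first time at which $P$ reaches a level $x>P(0)$. By (S2), $h^1(t)\ge0$. Hence $\LL^\mu(0,y;t,x)\ge-1$ for some $y\le P(0)$. Since $|x|+|y|\le2+x-y$, we obtain $(x-y)^2/t\le C(1+x-y)$, so $x-y\le C\sqrt t$. Levels below $P(0)$ are treated in the same way.
\end{proof}

\begin{prop}\label{comparison}
For each $\delta\in(0,1)$ there are $R>0$ and $\eps\in(0,T)$ with the following property. Suppose that $\LL$ and $\LL'$ satisfy (\ref{shape}), agree when $s\ge\eps$, and for some $\eta\in(0,1)$ satisfy
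\begin{equation}\label{tilted}
g'(\eps,y)=g(\eps,y)-\eta y,\qquad |y|\le R.
\end{equation}
If $P$ and $P'$ are solutions for $\LL$ and $\LL'$ with $P(0)=-\delta$ and $P'(0)=\delta$, then $P<P'$ on $[0,T]$.
\end{prop}

\begin{proof}
Primes mark objects built from $\LL'$ and $P'$. By Lemma \ref{paths} we can choose $R$ so that every path from time $0$ to either interface with weight at least $-1$ stays in $[-R,R]$. By the same lemma we can then choose $\eps$ so that $P\le-\delta/2$ and $P'\ge\delta/2$ on $[0,\eps]$, and so that, for $|y|\le R$, the geodesics attaining $g(\eps,y)$ and $g'(\eps,y)$ stay within $\delta/2$ of $y$.

Suppose that $P$ and $P'$ first meet at a time $\tau\in(\eps,T]$. Put $A=\max(h^1(\tau),(h^2)'(\tau))$. If $A<0$, then (S2) makes $P'-P$ nondecreasing just before $\tau$, which is impossible. So $A\ge0$.

Suppose that $A=h^1(\tau)$. Take a path $\pi\le P$ ending at $(\tau,P(\tau))$ with $|\pi|_\mu\ge A-\eta\delta/4$. Then $y=\pi(\eps)$ lies in $[-R,-\delta/2]$. Replace the part of $\pi$ before time $\eps$ by an $\LL'$-geodesic attaining $g'(\eps,y)$. The new path is nonpositive on $[0,\eps]$ and at most $P$ afterwards, so it is strictly of type 1 for $P'$. By (\ref{tilted}), its weight in $\LL'$ is at least
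\[
|\pi|_\mu+\eta\delta/2>A\ge\max((h^2)'(\tau),0).
\]
This contradicts (S1) for $P'$. If $A=(h^2)'(\tau)$, we start instead from a path of type 2 for $P'$. Now $y\ge\delta/2$ and $g(\eps,y)\ge g'(\eps,y)+\eta\delta/2$, and we contradict (S1) for $P$.
\end{proof}

Next we show that (\ref{tilted}) can be arranged with high probability. We need to control the values of $g$, and not only its increments.

\begin{lem}\label{tilt}
Fix $\eps,R>0$ and a smooth function $\psi$. As $\eta\to0$, the law of $g(\eps,\cdot)+\eta\psi$ on $[-R,R]$ converges in total variation to that of $g(\eps,\cdot)$.
\end{lem}

\begin{proof}
By scaling, take $\eps=1$. By (\ref{shape}), restricting the starting point to a large compact interval $J$ changes $g(1,\cdot)$ on $[-R,R]$ with arbitrarily small probability. After a translation it is therefore enough to treat $\tilde g(x)=\max_{y\in J}\LL(0,y;1,x)$ for $x\in[1,b]$, with $J\subset[1,\infty)$.

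By \cite[Section 3 and Proposition 5.1]{SV}, this function can be coupled with the parabolic Airy line ensemble $\mathcal A$ so that, for all sufficiently large $n$ (depending on the outcome),
\[
\tilde g(x)=F_n(x):=\max_{k\le n}\big(B_k+\mathcal A[(0,k)\to(x,1)]\big),\qquad x\in[1,b].
\]
Here the $B_k$ are measurable with respect to $\mathcal A$ on $(-\infty,0]$. The last passage value $\mathcal A[(0,k)\to(x,1)]$ is the maximum of $\sum_{j\le k}(\mathcal A_j(x_{j-1})-\mathcal A_j(x_j))$ over $0=x_k\le\dots\le x_0=x$. It is thus enough to treat $F_n$ for fixed $n$.

Modify $\psi$ outside $[1,b]$ so that it vanishes at $0$ and $b+1$. Adding $\eta\psi$ to each of $\mathcal A_1,\dots,\mathcal A_n$ on $[0,b+1]$ adds exactly $\eta\psi$ to $F_n$. Condition on the rest of the ensemble, which fixes the $B_k$. By the Brownian Gibbs property \cite{CH}, these $n$ curves then have a density with respect to independent Brownian bridges. Such a law is continuous in total variation under Cameron--Martin shifts, as one sees by approximating the density in $L^1$ by bounded continuous functions. Bounded convergence removes the conditioning.
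\end{proof}

\begin{prop}\label{unique}
Two random solutions $P_1,P_2$ on $[0,T]$, for the same landscape and both started at $0$, agree almost surely.
\end{prop}

\begin{proof}
Fix $t\le T$, and let $\overline P$ and $\underline P$ be the maximum and minimum of $P_1(t),P_2(t)$. Given $\delta$, choose $M$ so that (\ref{shape}) holds with probability at least $1-\delta$, and take $R,\eps$ from Proposition \ref{comparison}. By Lemma \ref{tilt}, for small $\eta$ we can couple two landscapes on $[0,\eps]$ so that (\ref{tilted}) holds with probability at least $1-\delta$. Continue both after time $\eps$ by one independent landscape, and call the results $\LL$ and $\LL'$.

Using translation invariance and conditional distributions, attach to $\LL$ a copy of $(P_1,P_2)$ translated by $-\delta$, and to $\LL'$ a copy translated by $\delta$. With probability at least $1-3\delta$, both solutions for $\LL$ lie below both solutions for $\LL'$. Hence
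\[
\PP(\overline P>x+2\delta)\le\PP(\underline P>x)+3\delta,\qquad x\in\R.
\]
Letting $\delta\to0$ shows that $\underline P$ stochastically dominates $\overline P$. Since $\underline P\le\overline P$, they agree almost surely. Continuity in $t$ completes the proof.
\end{proof}

\section{Key Estimates}

\subsection{Green's Function Estimates}

Let $Z(s,y;t,x)$ be the Green's function of $\partial_tv=\frac12\Delta v+av+v\dot W$, and define $K$ by
\[
Z(s,y;t,x)=\frac1{\sqrt{2\pi(t-s)}}\exp\Big(\lambda(t-s)-\frac{(x-y)^2}{2(t-s)}+K(s,y;t,x)\Big).
\]
The field $K$ does not depend on $a$. By \cite{AJRS}, $Z$ has a positive continuous version which satisfies the Chapman--Kolmogorov equation and depends only on the noise between times $s$ and $t$. The law of $K$ is invariant under translations, time reversal and the shears $(t,x)\mapsto(t,x+ct)$. Also, for each $T$ there is a random $C_T$ with
\begin{equation}\label{growth}
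|K(s,y;t,x)|\le C_T\log(2+|x|+|y|),\qquad0\le s<t\le T.
\end{equation}

For a time $t$ and a position $x$ we write $\bar t=2N^3t$ and $\bar x=2N^2x$. Wu's theorem \cite{Wu} states that
\begin{equation}\label{wu}
\LL_N(s,y;t,x):=N^{-1}\big[\log Z(\bar s,\bar y;\bar t,\bar x)-\lambda(\bar t-\bar s)\big]\longrightarrow\LL(s,y;t,x)
\end{equation}
in law, uniformly on compact subsets of $\{s<t\}$. We also need bounds at short time separations and large distances. They are proved in Appendix B.

\begin{prop}\label{green}
There is a tight family of random variables $(\Lambda_N)_{N\ge1}$ such that, for all $x,y$ and all $s,s'\in[0,t-1]$ with $|s-s'|\le1$,
\begin{align}
|K(s,y;t,x)|&\le\Lambda_NN\Big(\frac{t-s}{N^3}\Big)^{1/4}\Big(1+\frac t{N^3}+\frac{|x|+|y|}{N^2}\Big)^{1/4},\label{Kbound}\\
|K(s,y;t,x)-K(s',y;t,x)|&\le\Lambda_N(t+|x|+|y|)\,|s-s'|^{1/5}.\label{Kholder}
\end{align}
\end{prop}

\subsection{Mild Form Estimates}

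For $0\le s\le t$ define
\[
U^i_s(t,x)=\int_\R Z(s,y;t+1,x)\,u^i(s,y)\dd y .
\]
This is phase $i$, evolved from time $s$ to time $t+1$ as if there were no interface. The extra unit of time keeps us away from the singularity of $Z$. Write $\mathrm dp=\mathrm dp^+-\mathrm dp^-$ for the Jordan decomposition. The following mild form is proved in Appendix A.

\begin{prop}\label{mild}
Almost surely, for all $0\le s<t$ and almost every $x$,
\begin{equation}\label{sub}
u^i(t,x)\le\int_\R Z(s,y;t,x)u^i(s,y)\dd y .
\end{equation}
Moreover, for all $0\le s\le s'\le t$ and all $x$, with each $U$ evaluated at $(t,x)$,
\begin{align}
U^1_{s'}+\ell\int_s^{s'}Z(r,p(r);t+1,x)\dd p^+(r)&\le U^1_s,\label{kato}\\
U^1_{s'}-U^2_{s'}+\ell\int_s^{s'}Z(r,p(r);t+1,x)\dd p(r)&=U^1_s-U^2_s.\label{duhamel}
\end{align}
Inequality (\ref{kato}) also holds with $U^2$ and $\mathrm dp^-$.
\end{prop}

From now on $a$ stays in a bounded set. We enlarge $\Lambda_N$ so that it also bounds $C_1$ in (\ref{growth}) and $\sup_t|p(t)|/(1+t)$. It remains tight, by Proposition \ref{wellposed}. In the rest of this section all times lie in $[0,RN^3]$. Constants depend on $R$, $\ell$, $u_0$ and upper bounds for $|a|$ and $\Lambda_N$, but not otherwise on $N$. Each statement about one phase has a mirror image for the other.

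\begin{lem}
For $t-s\ge1$ put $E=CN((t-s)/N^3)^{1/4}(1+|x|/N^2)$. Then
\begin{equation}\label{gauss}
-\frac{(x-y)^2}{t-s}-E\le\log Z(s,y;t,x)-\lambda(t-s)\le-\frac{(x-y)^2}{4(t-s)}+E .
\end{equation}
For all $s\le t$,
\begin{equation}\label{far}
\log U^1_s(t,x)\le\lambda t+CN\Big(1+\frac{|x|}{N^2}\Big)-\frac{((x-p(s))^+)^2}{8(t+1-s)} .
\end{equation}
\end{lem}

\begin{proof}
In (\ref{Kbound}) use $|y|\le|x|+|x-y|$, and absorb the term linear in $|x-y|$ into the Gaussian by Young's inequality. The factor $(2\pi(t-s))^{-1/2}$ is absorbed because $E\ge CN^{1/4}$. This gives (\ref{gauss}). Next, (\ref{sub}) from time $0$ gives $u^1(s,y)\le\exp(\lambda s+CN(1+|y|/N^2))$, by (\ref{gauss}) if $s\ge1$ and by (\ref{growth}) if $s<1$. Insert this bound and (\ref{gauss}) in the definition of $U^1_s$, where the integral runs over $y\le p(s)$. Another use of Young's inequality gives (\ref{far}).
\end{proof}

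The next estimate captures the cancellation in the latent heat. Define
\[
S_s(t,x)=\sup\{Z(r,p(r');t+1,x):\ r,r'\in[s,t],\ |r-r'|\le1\}.
\]

\begin{prop}\label{latent}
For all sufficiently large $N$, all $s\le t$ and all $|x|\le RN^2$,
\[
U^1_t(t,x)\ge\tfrac12U^1_s(t,x)-\tfrac32U^2_s(t,x)-N^{60}S_s(t,x).
\]
\end{prop}

\begin{proof}
Write $z(r,y)=Z(r,y;t+1,x)$. For large $N$, all the times and positions involved are at most $N^4$ in absolute value. By (\ref{Kholder}) and the explicit Gaussian factor,
\[
|\log z(r,y)-\log z(r',y)|\le CN^8|r-r'|^{1/5}.
\]
Divide $[s,t]$ into at most $N^{55}$ intervals $[r_j,r_{j+1}]$ of length at most $N^{-50}$. On each of them $|z(r,y)-z(r_j,y)|\le\frac12z(r,y)$. Since $p$ is continuous and of finite variation,
\[
\Big|\int_{r_j}^{r_{j+1}}z(r_j,p(r))\dd p(r)\Big|=\Big|\int_{p(r_j)}^{p(r_{j+1})}z(r_j,y)\dd y\Big|\le2N^4S_s(t,x).
\]
Summing over $j$, and using (\ref{kato}) for both phases, we obtain
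\[
\ell\Big|\int_s^tz(r,p(r))\dd p(r)\Big|\le N^{60}S_s+\frac\ell2\int_s^tz(r,p(r))\,|\mathrm dp(r)|\le N^{60}S_s+\frac12(U^1_s+U^2_s).
\]
Now apply (\ref{duhamel}) with $s'=t$.
\end{proof}

\section{Pinning and the Scaling Limits}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By (\ref{Kbound}) with $N=1$, almost surely $|K|\le C(t+|x|+|y|)^{1/2}$ whenever $t-s\ge1$. Also $|p(r)|+1\le Cn$ for $r\le n+1$ and $n\ge1$. By (\ref{kato}) for both phases,
\[
\ell\int_n^{n+1}Z(r,p(r);n+2,x)\,|\mathrm dp(r)|\le\int_\R Z(0,y;n+2,x)|u_0(y)|\dd y .
\]
Integrate over $|x|\le Cn$. The left side becomes at least $e^{-C\sqrt n}\int_n^{n+1}|\mathrm dp|$. The right side becomes at most $e^{\lambda n+C\sqrt n}$, since there $|K|\le C(\sqrt n+|x-y|/\sqrt n)$. So $\int_n^{n+1}|\mathrm dp|\le e^{\lambda n+C\sqrt n}$, and we sum over $n$.
\end{proof}

For parts (ii) and (iii), take any sequence $N\to\infty$. By Skorokhod's theorem, along a subsequence we can realise copies of the system on one probability space so that, almost surely, $\LL_N\to\LL$ locally uniformly and $\sup_N\Lambda_N<\infty$. We argue for a fixed outcome. By (\ref{wu}) and the tail bound (\ref{gauss}), Laplace's principle applies to integrals of products of $Z$ over a fixed partition of macroscopic time.

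\subsection{The Supercritical Case}

The following lemma is part of the theory in \cite{RV}. We include a short proof.

\begin{lem}\label{interface}
Almost surely there is a continuous $I$ with $I(0)=0$ such that, for all $t>0$, the difference $g^1(t,x)-g^2(t,x)$ is positive for $x<I(t)$ and negative for $x>I(t)$. The law of $I(1)$ is that of $\mathcal T$.
\end{lem}

\begin{proof}
The function $d=g^1-g^2$ is continuous, and it is nonincreasing in $x$ by the usual exchange of crossing geodesics. By (\ref{shape}) it has the sign of $-x$ when $|x|$ is large, and also when $x\ne0$ is fixed and $t$ is small. Since $\mathcal T$ is unique and has no atoms, $d$ almost surely has no zero with rational coordinates.

Suppose that $d(t,x)=d(t,x')=0$ with $x<x'$. A geodesic attaining $g^2(t,x)$ also attains $g(t,x)$, so $d\le0$ along it. Likewise $d\ge0$ along a geodesic attaining $g^1(t,x')$. At a rational time just before $t$, the function $d$ then vanishes between the two geodesics, a contradiction. So the zero is unique, and hence continuous in $t$. Finally, $\PP(I(1)>x)=\PP(x+\mathcal T<0)=\PP(\mathcal T>x)$.
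\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $t_N\to t\ge0$ and $x<I(t)$, and put $T=2N^3t_N$. We show that $\liminf P_N(t_N)\ge x$. Together with its mirror image, this gives locally uniform convergence.

First let $t>0$. By (\ref{data}) and Laplace's principle,
\[
U^i_0(T,\bar x)=\exp\big(\lambda T+Ng^i(t,x)+o(N)\big).
\]
Consider the terms in $S_0(T,\bar x)$. If $r\ge N^{3/2}$, then (\ref{gauss}) bounds them by $\exp(\lambda T-\lambda N^{3/2}+CN)$. If $r\le N^{3/2}$, then $|p(r')|\le CN^{3/2}=o(N^2)$, so (\ref{wu}) bounds them by $\exp(\lambda T+N\LL(0,0;t,x)+o(N))$. Now
\[
\LL(0,0;t,x)\le g^2(t,x)<g^1(t,x).
\]
Thus $U^1_0$ dominates in Proposition \ref{latent}, and $U^1_T(T,\bar x)\ge e^{\lambda T-CN}$.

The last bound also holds if $t=0$. Indeed, then $x<0$, and (\ref{gauss}) gives $U^1_0(T,\bar x)\ge e^{\lambda T-CN}$. With the same splitting in $r$, it shows that $U^2_0$ and $S_0$ are eventually below $e^{\lambda T-BN}$, for every $B$.

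In both cases (\ref{far}), with both times equal to $T$, gives $p(T)\ge\bar x-C\sqrt N$.
\end{proof}

\subsection{The Critical Window}

Now $\lambda=\mu/(2N^2)$, so that $N^{-1}\log Z(\bar s,\bar y;\bar t,\bar x)\to\LL^\mu(s,y;t,x)$.

\begin{lem}\label{tight}
On bounded time intervals, $|P_N(t)-P_N(s)|^2\le C(|t-s|+N^{-3})$.
\end{lem}

\begin{proof}
Let $s<t\le RN^3$ and $x=p(t)$, and suppose that $D=p(t)-p(s)\ge1$. The measure $\mathrm dp^+$ gives mass at least one to $\{r\in[s,t]:x-1\le p(r)\le x\}$. So (\ref{kato}) and (\ref{gauss}) give $\log U^1_s(t,x)\ge-CN(1+|x|/N^2)$. Comparing with (\ref{far}),
\[
D^2\le CN(t+1-s)(1+|p(t)|/N^2).
\]
The same holds for decrements. Taking $s=0$ gives $|p(t)|\le CN^2$, and the claim follows.
\end{proof}

The laws of the $P_N$ are therefore tight. Passing to a further subsequence and a new Skorokhod representation, we may also assume that $P_N\to P$ locally uniformly. The next two lemmas bound the phases above and below in terms of paths.

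\begin{lem}\label{upper}
Let $t>0$ and $A>h^1(t)$. For each $s<t$ close enough to $t$ there is a neighbourhood of $(t,P(t))$ such that, for large $N$, $U^1_{\bar s}(\bar t',\bar x')\le e^{NA}$ for all $(t',x')$ in that neighbourhood.
\end{lem}

\begin{proof}
For $m=2^k$ and $t_j=jt/m$, let
\[
H_k=\max\Big\{\sum_{j=1}^m\LL^\mu(t_{j-1},y_{j-1};t_j,y_j):\ y_j\le P(t_j)\text{ for }j<m,\ y_m=P(t)\Big\}.
\]
Suppose that $H_k\ge A$ for all $k$. By Lemma \ref{paths}(i), a subsequence of the maximisers converges uniformly to a path $\pi$ of type 1. Since coarsening increases sums, the sum for $\pi$ over each dyadic partition is at least $A$. By continuity this holds for every partition, so $|\pi|_\mu\ge A$. This is a contradiction, and we fix $k$ with $H_k<A$.

Iterate (\ref{sub}) over the times $\bar t_j$, using that $u^1(\bar t_j,\cdot)$ vanishes to the right of $p(\bar t_j)$. This bounds $U^1_{\bar t_{m-1}}(\bar t',\bar x')$ by an $m$-fold integral of a product of Green's functions. By Laplace's principle, that integral is at most $\exp(N(H+o(1)))$, where $H$ is the maximum above with final point $(t',x')$. The error is locally uniform and $H$ is continuous in $(t',x')$, so the claim holds for $s=t_{m-1}$. By (\ref{kato}), $U^1_s$ is nonincreasing in $s$.
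\end{proof}

\begin{lem}\label{lower}
Let $\pi$ be a path on $[0,s]$ with $\pi<P$ on all of $[0,s]$. Then for $t>s$ and $x\in\R$,
\[
\liminf_{N\to\infty}N^{-1}\log U^1_{\bar s}(\bar t,\bar x)\ge|\pi|_\mu+\LL^\mu(s,\pi(s);t,x).
\]
\end{lem}

\begin{proof}
We may assume that $|\pi|_\mu>-\infty$. Partition $[0,s]$ by points $s_j=j\kappa$, and let $A_j$ be the sum of $\LL^\mu$ along $\pi$ over the first $j$ intervals. There are $d>0$ and $C$, independent of small $\kappa$, such that $A_j\ge|\pi|_\mu-C$ and $P-\pi(s_{j+1})>d$ on $[s_j,s_{j+1}]$. We prove by induction that, for $t>s_j$ and locally uniformly in $x$,
\begin{equation}\label{induction}
N^{-1}\log U^1_{\bar s_j}(\bar t,\bar x)\ge A_j+\LL^\mu(s_j,\pi(s_j);t,x)-o(1).
\end{equation}
For $j=0$ this follows from (\ref{data}), since $\pi(0)<0$.

Assume (\ref{induction}) for $j$, and let $|y-2N^2\pi(s_{j+1})|\le1$. At the point $(\bar s_{j+1},y)$ we have $U^1_{\bar s_j}\ge\exp(N(A_{j+1}-o(1)))$. At the same point, (\ref{far}) and (\ref{gauss}) give
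\[
U^2_{\bar s_j}+S_{\bar s_j}\le\exp\big(N(C-d^2/(5\kappa))\big)
\]
for large $N$, with $C$ independent of $\kappa$. If $\kappa$ is small, these terms are negligible for every $j$. Proposition \ref{latent} then gives $U^1_{\bar s_{j+1}}(\bar s_{j+1},y)\ge\exp(N(A_{j+1}-o(1)))$. By the Chapman--Kolmogorov equation,
\[
U^1_{\bar s_{j+1}}(\bar t,\bar x)=\int_\R U^1_{\bar s_{j+1}}(\bar s_{j+1},y)\,Z(\bar s_{j+1}+1,y;\bar t+1,\bar x)\dd y,
\]
and (\ref{induction}) follows for $j+1$. The final sum $A_j$ is at least $|\pi|_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limitthm} and Theorem \ref{main}(ii)]
We check that $P$ is a solution. By symmetry it is enough to check the first half of each condition.

Suppose that (S1) fails at $t$. Then there is a path $\pi$, strictly of type 1, and a number $A$ with $|\pi|_\mu>A>\max(h^2(t),0)$. Choose $s<t$ close to $t$. By the mirror image of Lemma \ref{upper} and by (\ref{gauss}), for $x$ near $P(t)$ and large $N$,
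\[
U^2_{\bar s}(\bar t,\bar x)\le e^{NA},\qquad S_{\bar s}(\bar t,\bar x)\le e^{CN(t-s)^{1/4}}\le e^{NA}.
\]
Apply Lemma \ref{lower} to the restriction of $\pi$ to $[0,s]$. The resulting lower bound is continuous in $x$ and is at least $|\pi|_\mu$ at $x=P(t)$. So it exceeds $A$ for some $x$ slightly larger than $P(t)$. Proposition \ref{latent} gives $U^1_{\bar t}(\bar t,\bar x)\ge1$ for large $N$. But then (\ref{far}) gives $\bar x\le p(\bar t)+C\sqrt N$, so $x\le P(t)$, a contradiction.

For (S2), let $h^1(t)<A<0$, put $x=P(t)$ and take $s$ from Lemma \ref{upper}. Choose $t'>t$ so close to $t$ that $U^1_{\bar s}(\bar t',\bar x)\le e^{NA}$ for large $N$ and, by (\ref{shape}), $\LL^\mu(t,x;t',x)>A/2$. By continuity there is $\kappa\in(0,t-s)$ such that $\LL^\mu(r,P(r);t',x)>A/2$ for $r\in[t-\kappa,t]$. By (\ref{kato}), for large $N$,
\[
\ell\,e^{NA/2}\int_{2N^3(t-\kappa)}^{2N^3t}\mathrm dp^+\le e^{NA}.
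\]
So the upward variation of $P_N$ on $[t-\kappa,t]$ tends to zero, and $P$ is nonincreasing there.

Thus every subsequential limit $(\LL,P)$ is a random solution. Take two such limits, possibly the same, and realise them conditionally independently given $\LL$. They agree by Proposition \ref{unique}. Hence $P$ is a measurable function of $\LL$ which does not depend on the subsequence. This proves both results.
\end{proof}

\section{Behaviour of the Critical Interface}

We now show that $2/3$ is the true exponent at the critical point, and that the latent heat remains visible in the limit.

\begin{prop}
For every $c>0$, the process $c^{-2/3}\cP_0(c\,\cdot)$ has the law of $\cP_0$. Almost surely, for every $t>0$, the path $\cP_0$ is not constant on $[0,t]$, but it is constant on some nontrivial subinterval of $[0,t]$.
\end{prop}

\begin{proof}
For $\mu=0$, Definition \ref{limitproblem} is invariant under the scaling of $\LL$, so uniqueness gives the first claim. Uniqueness also shows that $\cP_0|_{[0,t]}$ depends only on the landscape up to time $t$. The two events in question decrease as $t\downarrow0$, and their probabilities do not depend on $t$. By Kolmogorov's zero-one law, it is enough to show that each has positive probability for some $t$. We use the fact that passage times and geodesics of exponential last passage percolation converge to those of $\LL$ \cite{DV}.

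\emph{The interface sticks.} For large $B$, with positive probability $g^1(t,B)\le-1$ and $g^2(t,-B)\le-1$ for all $t\in(0,1]$. On this event (S2) gives $|\cP_0|<B$ on $[0,1]$. The variable $g(1,0)$ has a Tracy--Widom law, which has full support. So for each sufficiently short interval $J$, with positive probability $g(1,\cdot)\le-1$ on $J$. Cover $[-B,B]$ by finitely many such intervals. All these events are countable intersections of decreasing events in single values of $\LL$. Harris's inequality passes to the limit from last passage percolation, so they occur together with positive probability. Then $h^1(1),h^2(1)<0$, and (S2) makes $\cP_0$ constant just before time $1$.

\emph{The interface moves.} Take two independent last passage environments, and glue the part of the first in $\{x<-1\}$ to the part of the second in $\{x>-1\}$. A subsequential limit gives independent landscapes $\LL',\LL''$ and a glued landscape $\LL$. Over short times geodesics stay near straight segments. Hence paths in $\{x<-1\}$ have the same weight in $\LL$ and $\LL'$, and paths in $\{x>-1\}$ have the same weight in $\LL$ and $\LL''$.

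For the wall $P\equiv0$, the function $\max(h^2,0)$ is therefore bounded on $(0,2]$ by a finite variable $Y$ determined by $\LL''$. Follow the $\LL$-geodesic from $(1,-2)$ to $(2,0)$ until it first hits $0$, and let $Y'$ be the weight of this piece. Choose $B$ with $\PP(Y-Y'<B)>0$. Let $F$ be the event that some path in $\{x<-1\}$ from $(0,-2)$ to $(1,-2)$ has weight at least $B$. It depends only on $\LL'$ before time $1$, so it is independent of $(Y,Y')$.

For some $b$, with positive probability the geodesic from $(0,0)$ to $(1,0)$ has weight at least $1$ and stays in $[-b,b]$. Concatenating $n$ independent rescaled copies gives a path of duration one and weight at least $n^{2/3}$, within $bn^{-2/3}$ of a fixed position. So $\PP(F)>0$. On $F\cap\{Y-Y'<B\}$ there is a path, strictly of type 1, of weight greater than $Y$. Thus $P\equiv0$ violates (S1) on $[0,2]$ with positive probability.
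\end{proof}

\appendix

\section{Proof of Propositions \ref{wellposed} and \ref{mild}}

We solve the enthalpy equation by monotonicity, as in \cite{BDP}; see \cite{DGG} for white noise in this setting. We then show that the solution has a single sharp interface.

\subsection{The Enthalpy Equation}

Let $\beta(r)=(r-\ell)^+-r^-$. Every solution has $u=\beta(X)$, so (\ref{enthalpy}) is a closed equation for $X$. Let $H\supset V$ be the space with norm $\|f\|_H^2=\langle\rho f,(1-\Delta)^{-1}\rho f\rangle$. Since $|\rho'|,|\rho''|\le\rho$, integration by parts gives, for $f,v\in V$,
\begin{equation}\label{mono}
\langle f,\Delta v+2av\rangle_H\le-\langle f,v\rangle_V+C\|f\|_H\|v\|_V .
\end{equation}
The kernel of $(1-\Delta)^{-1}$ equals $\frac12$ on the diagonal. So multiplication by $v$, as a map $L^2(\R)\to H$, has squared Hilbert--Schmidt norm $\frac12\|v\|_V^2$. If $f=X-\tilde X$ and $v=\beta(X)-\beta(\tilde X)$, then $fv\ge v^2$, and
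\[
\langle f,\Delta v+2av\rangle_H+\tfrac12\|v\|_V^2\le-\tfrac14\langle f,v\rangle_V+C\|f\|_H^2 .
\]
This is weak monotonicity. Taking $\tilde X=0$ gives coercivity, since $2r\beta(r)\ge r^2-\ell^2$. Hemicontinuity and linear growth hold because $\beta$ is Lipschitz. By \cite[Theorem 4.2.4]{LR}, there is a unique adapted solution $X$ which lies in $L^2(\Omega\times[0,T];V)$ for all $T$, and it is continuous in $H$. This proves uniqueness in Proposition \ref{wellposed}.

\subsection{The Interface Is Sharp}

Let $\Pi$ denote averaging over the cells $[k\eps,(k+1)\eps)$, and let $\Delta_\eps$ be the discrete Laplacian. For functions constant on cells, consider the system with Lipschitz coefficients
\[
\mathrm dX^\eps=(\tfrac12\Delta_\eps u^\eps+au^\eps)\dd t+\Pi(u^\eps\dd W),\qquad u^\eps=\beta(X^\eps),\qquad X^\eps(0)=\Pi X(0).
\]
We claim that it preserves the closed set $\Sigma=\{X:\ X_k<\ell\text{ implies }X_j\le0\text{ for all }j>k\}$. The system is the limit of a splitting scheme with two steps. One step multiplies each $\beta(X_j)$ by a positive factor and leaves $X_j-\beta(X_j)$ unchanged, so it preserves $\Sigma$. The other is
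\[
X_j'=X_j+\theta(u_{j+1}+u_{j-1}-2u_j),\qquad0<\theta\le1/3 .
\]
This clearly preserves $\Sigma$ if all $X_j\ge\ell$ or all $X_j\le0$. Otherwise let $k$ be the first index with $X_k<\ell$. Then $X'_j\ge\ell$ for $j\le k-2$ and $X'_j\le0$ for $j\ge k+1$. If $u_{k-1}\ge|u_k|$, then $X'_{k-1}\ge\ell$. If not, then $X_k=u_k<0$ and $X'_k\le0$. In both cases $X'\in\Sigma$, which proves the claim.

To compare $X^\eps$ with $X$, let $Q$ be convolution with $\eps^{-1}(1-|x|/\eps)^+$ followed by $\Pi$. Then $Q\Delta=\Delta_\eps\Pi$. With $D=X^\eps-QX$ and $v=u^\eps-u$,
\[
\mathrm dD=\big(\tfrac12\Delta_\eps\Pi v+a\Pi v+a(\Pi-Q)u\big)\dd t+\Pi(v\dd W)+(\Pi-Q)(u\dd W).
\]
Define $V_\eps$ and $H_\eps$ using $\Pi\rho$ and $\Delta_\eps$. Summation by parts gives the analogue of (\ref{mono}), uniformly in $\eps\le1$. Also
\[
\langle D,\Pi v\rangle_{V_\eps}=\langle D,v\rangle_{V_\eps}\ge\|v\|^2_{V_\eps}-\|X-QX\|_{V_\eps}\|v\|_{V_\eps}.
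\]
The diagonal value of $(1-\Delta_\eps)^{-1}$ is $(4+\eps^2)^{-1/2}$, so the first noise term has squared Hilbert--Schmidt norm at most $\frac12\|v\|_{V_\eps}^2$. For the second it is at most $C\eps\|u\|_V^2$, because $(\Pi-Q)\delta_y$ has mean zero, has total mass at most two and lives on three cells. It\^o's formula gives
\[
\frac{\mathrm d}{\mathrm dt}\E\|D\|^2_{H_\eps}+\frac16\E\|v\|_{V_\eps}^2\le C\,\E\big[\|D\|^2_{H_\eps}+\|X-QX\|_V^2+\|(\Pi-Q)u\|_V^2+\eps\|u\|_V^2\big].
\]
By Gronwall's inequality, $u^\eps\to u$ in $L^2(\Omega\times[0,T];V)$. Along a subsequence, $X^\eps(t)\to X(t)$ in distributions for almost every $(\omega,t)$. Since $X^\eps\in\Sigma$, it follows that $X(t)-u(t)=\ell\one_{\{x<p(t)\}}$ for almost every $t$, for some $p(t)\in[-\infty,\infty]$.

\subsection{The Mild Form}

The processes $X^\eps_j$ have no local time at $0$ or $\ell$, since their volatility vanishes linearly there. Also $\one_{\{u^\eps>0\}}\Delta_\eps u^\eps\le\Delta_\eps(u^\eps)^+$, and likewise for $-u^\eps$. Apply Tanaka's formula and let $\eps\to0$. For nonnegative $\varphi\in C_c^\infty([0,\infty)\times\R)$ we obtain
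\[
\nu^i(\varphi):=\langle u_0^i,\varphi(0)\rangle+\int_0^\infty\langle u^i,(\partial_t+\tfrac12\Delta+a)\varphi\rangle\dd t+\int_0^\infty\!\!\int_\R u^i\varphi\,W(\mathrm dx,\mathrm dt)\ge0 .
\]
So the $\nu^i$ are adapted Radon measures, and $\nu^1-\nu^2=\ell\,\partial_t\one_{\{x<p(t)\}}$. We claim that, for almost every $(t,x)$,
\begin{equation}\label{rep}
u^i(t,x)+\int_{[0,t)\times\R}Z(r,y;t,x)\,\nu^i(\mathrm dr,\mathrm dy)=\int_\R Z(0,y;t,x)u_0^i(y)\dd y .
\end{equation}
For $f\in C_c^\infty((0,\infty)\times\R)$ let $\mathcal E=\exp(W(f)-\frac12\|f\|_2^2)$, and let $Z^f$ be the Green's function of $\partial_t-\frac12\Delta-a-f$. By Girsanov's theorem, $\E[\mathcal Eu^i]$ solves the corresponding deterministic equation with source $-\E[\mathcal E\nu^i]$, and so satisfies Duhamel's formula with $Z^f$. Also $\E[\mathcal EZ(r,y;t,x)\,|\,\mathcal F_r]=\E[\mathcal E\,|\,\mathcal F_r]\,Z^f(r,y;t,x)$. Since $\nu^i$ is adapted, optional projection gives $\E[\mathcal E\int Z\dd\nu^i]=\int Z^f\dd\E[\mathcal E\nu^i]$. The two sides of (\ref{rep}), integrated against a nonnegative test function, thus have the same finite expectation against every $\mathcal E$. They are functions of $W$, so they agree, by uniqueness of Laplace transforms.

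By (\ref{rep}) and (\ref{growth}), $|u|\le C(1+|x|)^C$ on $[0,T]\times\R$ for a random $C$. Consider the triples $(p,u^1,u^2)$ with $p\in[-\infty,\infty]$, where $u^1,u^2\ge0$ obey this bound and are supported to the left and right of $p$ respectively. They form a compact set for the weak topology of $V$. The map to the distribution $u^1-u^2+\ell\one_{\{x<p\}}$ is continuous and injective on this set. Since $X$ is continuous in $H$, the decomposition holds for every $t$, with $p$ continuous and $u^1,u^2$ weakly continuous.

As $\partial_t\one_{\{x<p(t)\}}$ is a Radon measure, $p$ has locally finite variation while it is finite, and $\nu^1-\nu^2=\ell\,\delta_{p(t)}\dd p(t)$. Hence $\nu^1\ge\ell\,\delta_{p(t)}\dd p^+$ and $\nu^2\ge\ell\,\delta_{p(t)}\dd p^-$. Integrate (\ref{rep}) for $i=1$ against $e^x$ and take expectations. This gives
\[
\ell\,\E\big[e^{\max_{s\le t}p(s)}-1\big]\le\E\int_{[0,t]\times\R}e^y\,\nu^1(\mathrm dr,\mathrm dy)\le Ce^{Ct}.
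\]
The mirror bound holds for $\min p$. So $p$ stays finite, and Proposition \ref{wellposed} is proved.

Finally, take (\ref{rep}) at time $s$ and integrate it against $Z(s,\cdot\,;t,x)$, where $t>s$. This gives
\[
\int_\R Z(s,y;t,x)u^i(s,y)\dd y+\int_{[0,s)\times\R}Z(r,y;t,x)\,\nu^i(\mathrm dr,\mathrm dy)=\int_\R Z(0,y;t,x)u_0^i(y)\dd y
\]
for almost every $s$. The first term is continuous in $s$ and the second is monotone, so it holds for all $s<t$. Subtracting two instances gives (\ref{kato}) and (\ref{duhamel}). Comparison with (\ref{rep}) gives (\ref{sub}) for almost every $t$, and weak continuity extends it to all $t$. \qed

\section{Proof of Proposition \ref{green}}

Write $\|\cdot\|_k$ for the norm of $L^k(\Omega)$ and $b(t)=\max(t^{1/4},t^{1/3})$. We start from the known bounds
\begin{equation}\label{moments}
\|K(0,0;t,0)\|_k\le C_kb(t),\qquad\|K(0,0;t,x)-K(0,0;t,0)\|_k\le C_k|x|^{1/2}.
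\end{equation}
For $t\ge1$, the first follows from the tail estimates of \cite{CG1,CG2}. The second follows from \cite[Theorem 1.3]{CGH} when $|x|\le t^{2/3}$, and from the first otherwise. For $t\le1$, both follow from the chaos estimates and negative moment bounds in \cite[Section 3]{AJRS}.

We next bound time increments. By the Chapman--Kolmogorov equation,
\[
K(0,0;t+\delta,0)-K(0,0;t,0)=\log\int e^{F(z)}\gamma(\mathrm dz),
\]
where $\gamma$ is a centred Gaussian law of variance at most $\delta$, and
\[
F(z)=K(0,0;t,z)-K(0,0;t,0)+K(t,z;t+\delta,0).
\]
Put $b=b(\delta)$. By (\ref{moments}) and the symmetries of $K$, we have $\|F(0)\|_k\le C_kb$ and $\|F(z)-F(z')\|_k\le C_k|z-z'|^{1/2}$. Kolmogorov's criterion on the scale $b^2$ gives $|F(z)|\le A(b+|z|/b)$, where all moments of $A$ are bounded uniformly in $t$ and $\delta$. The logarithm is therefore bounded in absolute value by
\[
Ab+C(A\sqrt\delta/b+A^2\delta/b^2)\le C(1+A^2)b .
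\]
After a shear, this and (\ref{moments}) give
\begin{equation}\label{incr}
\|K(s,y;t+\delta,x')-K(s,y;t,x)\|_k\le C_k\Big(b(\delta)+|x-x'|^{1/2}+\Big(\frac{\delta|x-y|}{t-s}\Big)^{1/2}\Big).
\end{equation}
Time reversal gives the corresponding bound for increments in $(s,y)$.

On a cube of side $1/4$ meeting $\{t-s\ge1\}$, Kolmogorov's criterion shows that the $\frac15$-H\"older constant of $K$ has $L^k$ norm at most $C_k(1+|x|+|y|)^{1/2}$. The Borel--Cantelli lemma gives (\ref{Kholder}).

For (\ref{Kbound}), let $\tau\in\{\frac12,1,2,4,\dots\}$, let $j\ge0$ be an integer and let $m\in\mathbb Z^2$. Let $l$ be the affine function with $l(j\tau)=m_1\tau^{2/3}$ and $l((j+5)\tau)=m_2\tau^{2/3}$. Let $\Xi_{\tau,j,m}$ be the supremum of $\tau^{-1/3}|K|$ over the box
\[
s/\tau\in[j,j+1],\qquad t/\tau\in[j+2,j+5],\qquad|y-l(s)|,\ |x-l(t)|\le\tau^{2/3}.
\]
Its law does not depend on $j$ or $m$. By (\ref{moments}), (\ref{incr}) and Kolmogorov's criterion, its moments are bounded uniformly in $\tau$. Put $\sigma=\tau/N^3$ and $w=1+(j+1)\sigma+|m|\sigma^{2/3}$, and define
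\[
\Lambda_N'=\sup_{\tau,j,m}\ \Xi_{\tau,j,m}\,\sigma^{1/12}w^{-1/4}.
\]
The sum of $w^{-12}$ over $j$ and $m$ is at most $C\sigma^{-7/3}$ if $\sigma\le1$, and at most $C\sigma^{-6}$ if $\sigma>1$. Hence
\[
\E(\Lambda_N')^{48}\le C\sum_\tau\sigma^4\sum_{j,m}w^{-12}\le C,
\]
uniformly in $N$. Each $(s,y;t,x)$ with $s\ge0$ and $t-s\ge1$ lies in a box with $2\tau\le t-s\le4\tau$ and $w\le C(1+t/N^3+(|x|+|y|)/N^2)$. So (\ref{Kbound}) holds with a constant multiple of $\Lambda_N'$. \qed

\begin{thebibliography}{99}\small
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, The Green's function of the parabolic Anderson model and the continuum directed polymer, arXiv:2208.11255.
\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions, \emph{Comm. Pure Appl. Math.} 64 (2011).
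\bibitem{ADKT} D. C. Antonopoulou, D. Dimitriou, G. Karali and K. Tzirakis, Malliavin calculus for the one-dimensional stochastic Stefan problem, arXiv:2407.20389.
\bibitem{BDP} V. Barbu and G. Da Prato, The two phase stochastic Stefan problem, \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{BSS} G. Barles, H. M. Soner and P. E. Souganidis, Front propagation and phase field theory, \emph{SIAM J. Control Optim.} 31 (1993).
\bibitem{CG1} I. Corwin and P. Ghosal, Lower tail of the KPZ equation, \emph{Duke Math. J.} 169 (2020).
\bibitem{CG2} I. Corwin and P. Ghosal, KPZ equation tails for general initial data, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{CGH} I. Corwin, P. Ghosal and A. Hammond, KPZ equation correlations in time, \emph{Ann. Probab.} 49 (2021).
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, \emph{Invent. Math.} 195 (2014).
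\bibitem{DGG} K. Dareiotis, M. Gerencs\'er and B. Gess, Porous media equations with multiplicative space-time white noise, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem{DV} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{DZ} D. Dauvergne and L. Zhang, The directed landscape in half-space, arXiv:2604.10020.
\bibitem{FP} P. A. Ferrari and L. P. R. Pimentel, Competition interfaces and second class particles, \emph{Ann. Probab.} 33 (2005).
\bibitem{HK} B. Hambly and J. Kalsi, Stefan problems for reflected SPDEs driven by space-time white noise, \emph{Stochastic Process. Appl.} 130 (2020), 924--961.
\bibitem{KM} M. Keller-Ressel and M. S. M\"uller, A Stefan-type stochastic moving boundary problem, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 4 (2016), 746--790.
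\bibitem{KZS} K. Kim, Z. Zheng and R. B. Sowers, A stochastic Stefan problem, \emph{J. Theoret. Probab.} 25 (2012).
\bibitem{LS} S. Ledger and A. S{\o}jmark, The supercooled Stefan problem with transport noise: weak solutions and blow-up, arXiv:2409.20421.
\bibitem{LR} W. Liu and M. R\"ockner, \emph{Stochastic Partial Differential Equations: An Introduction}, Springer, 2015.
\bibitem{MQR} G. Moreno Flores, J. Quastel and D. Remenik, Endpoint distribution of directed polymers in 1+1 dimensions, \emph{Comm. Math. Phys.} 317 (2013).
\bibitem{Mu} M. S. M\"uller, A stochastic Stefan-type problem under first-order boundary conditions, \emph{Ann. Appl. Probab.} 28 (2018), 2335--2369.
\bibitem{RV} M. Rahman and B. Vir\'ag, Infinite geodesics, competition interfaces and the second class particle in the scaling limit, arXiv:2112.06849.
\bibitem{SV} S. Sarkar and B. Vir\'ag, Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition, \emph{Ann. Probab.} 49 (2021).
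\bibitem{TRCS} G. Tripathy, A. Rocco, J. Casademunt and W. van Saarloos, The universality class of fluctuating pulled fronts, arXiv:cond-mat/0102250.
\bibitem{Wu} X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.
\bibitem{ZS} Z. Zheng and R. B. Sowers, Stochastic Stefan problems driven by standard Brownian sheets, arXiv:1210.7208.
\end{thebibliography}

\end{document}
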